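\documentclass[leqno,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\oX}{\overline{X}}
\newcommand{\tpi}{\tilde{\pi}}

\begin{document}

\title[The Baum--Connes conjecture in rank one]{THE BAUM--CONNES CONJECTURE WITH COEFFICIENTS FOR GROUPS OF RANK ONE}
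\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Completing a program of Julg, we use hypoelliptic analysis on the boundary of a symmetric space to prove the Baum--Connes conjecture with coefficients for $Sp(n,1)$ and $F_{4(-20)}$. The conjecture follows for all closed subgroups of connected groups whose simple factors have real rank at most one and, together with a theorem of Lafforgue, for all locally compact hyperbolic groups. The main step concerns the exact forms of middle degree in the Rumin complex of the boundary. We show that in their natural Sobolev norm they form a finite sum of discrete series, and that their Poisson transform commutes modulo compact operators with the continuous functions on the compactified symmetric space.
\end{abstract}

\maketitle

\section{Introduction}

The tangent groupoid of a Heisenberg manifold was introduced in~\cite{Po} as a tool for the index theory of hypoelliptic operators. The groupoid has since been constructed for all filtered manifolds (\cite{CP}, \cite{vEY}), and the index theorem has been proved in great generality (\cite{vE}, \cite{BvE}, \cite{Mo}). In noncommutative geometry the index theorem is the first case of a larger statement. Connes' tangent groupoid~\cite{Co} is the model for the assembly map
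\begin{equation}\label{eq:assembly}
 \mu_{A}:K_{*}^{\op{top}}(G;A)\longrightarrow K_{*}(A\rtimes_{r}G),
\end{equation}
defined for a second countable locally compact group $G$ and a separable $G$-$C^{*}$-algebra $A$. The group $G$ satisfies the \emph{Baum--Connes conjecture with coefficients} if $\mu_{A}$ is bijective for every $A$~\cite{BCH}. This form of the conjecture passes to closed subgroups, so for a Lie group it settles the problem for all discrete subgroups at once.

Hypoelliptic operators entered this subject through the simple Lie groups of real rank one. Kasparov~\cite{Ka1} proved the conjecture for $SO(n,1)$ with the de Rham complex of the conformal sphere. Julg and Kasparov~\cite{JK} proved it for $SU(n,1)$ with the Rumin complex of the CR sphere, which is a Heisenberg manifold. They showed that Kasparov's element $\gamma$ is equal to $1$. This is false for the remaining groups, $Sp(n,1)$ with $n\geq 2$ and $F_{4(-20)}$, because they have property~(T). For these groups the conjecture is known for $A=\C$ (see~\cite{La1}, \cite{CEN}). With coefficients it is known for their cocompact lattices, by Lafforgue's theorem on hyperbolic groups~\cite{La3}, which does not apply to the connected groups themselves. The result for $Sp(n,1)$ was announced by Julg~\cite{Ju1} in 2002. The later accounts~\cite{Ju2} and~\cite{GJV} present it as a program with steps still to be carried out, and parts of this program are the subject of~\cite{CHJ} and~\cite{JN}. To our knowledge no complete proof has appeared.

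In this paper we prove that \emph{$Sp(n,1)$ and $F_{4(-20)}$ satisfy the Baum--Connes conjecture with coefficients} (Theorem~\ref{thm:main}). We deduce the conjecture for every closed subgroup of a connected group whose simple factors have real rank at most one (Corollary~\ref{cor:connected}), and for every locally compact hyperbolic group (Corollary~\ref{cor:hyperbolic}). The plan of the proof is Julg's, and it has two steps.

The first step is to resolve the trivial representation. Let $X=G/K$ have dimension $2m$ and let $\oX=X\cup S$ be its visual compactification. The sphere $S$ is a Carnot--Carath\'eodory manifold whose tangent groups are of Heisenberg type. We cut its Rumin complex in the middle and continue it inside $X$, which gives an exact sequence of $G$-modules
\begin{equation}\label{eq:intro-resolution}
 0\to\C\to\cH_{0}\to\cdots\to\cH_{m-1}\to L^{2}(X,\cE^{+})\to L^{2}(X,\cE^{-})\to 0
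\end{equation}
(Theorem~\ref{thm:resolution}). Here the $\cH_{k}$ are Sobolev spaces of forms on $S$, and the last arrow comes from a Dirac operator.

The difficulty is the arrow which leaves the boundary. It must be bounded, have the right range, and commute with $C(\oX)$ modulo compact operators. For $SU(n,1)$ this is done in~\cite{JK} with explicit Szeg\H{o} maps (see also~\cite{KW}, \cite{CHJ}). We use no formula for this arrow. A root count shows that the middle operator of the Rumin complex is homogeneous of order two (Lemma~\ref{lem:weights}). The resulting cancellation gives a square function estimate (Proposition~\ref{prop:square}), and duality turns this estimate into an equivalence of norms (Proposition~\ref{prop:discrete}). The commutation property then comes from a Hilbert--Schmidt bound (Proposition~\ref{prop:pseudolocal}). This is the new part of the proof, and it is the same for complex, quaternionic and octonionic hyperbolic spaces.

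The second step is to pass to $K$-theory. The representations in~(\ref{eq:intro-resolution}) are not unitary, but they can be deformed into unitary ones through representations of subexponential growth. Such estimates go back to Cowling (\cite{Cow}, \cite{ACD}), and the critical one was obtained for $Sp(n,1)$ by Julg and Nishikawa~\cite{JN}. At the unitary end we get $\gamma$, by an argument of~\cite{JK}. By an argument of Higson and Lafforgue~\cite{La2}, the deformation forces $\gamma$ to act as the identity on $K_{*}(A\rtimes_{r}G)$. We include proofs of these three ingredients in the form in which we need them.

The paper is organized as follows. Section~\ref{sec:boundary} contains the analysis on $S$. In Section~\ref{sec:resolution} we construct the resolution~(\ref{eq:intro-resolution}), and in Section~\ref{sec:assembly} we apply it to the assembly map.

\section{The boundary of a rank one symmetric space}\label{sec:boundary}

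In this section we describe the geometry of the boundary, prove two facts about the action of $G$ on its Sobolev spaces, and determine the weights of its Rumin complex. Until Subsection~\ref{sub:main}, $G$ is one of the adjoint groups $PU(n,1)$ and $PSp(n,1)$, $n\geq 2$, or $F_{4(-20)}$. We use~\cite{Kn} for the standard facts on semisimple groups.

\subsection{The conformal structure of the boundary}
Let $X=G/K$ have origin $o$ and curvature in $[-4,-1]$, and set $\ell(g)=\op{dist}(o,go)$. We fix $a_{t}=\exp(tY)$ such that $t\mapsto a_{t}o$ is a unit speed geodesic. The eigenspaces of $\op{ad}Y$ give a grading $\fg=\fg_{-2}\oplus\cdots\oplus\fg_{2}$. Let $\fn=\fg_{1}\oplus\fg_{2}$ and $N=\exp\fn$, let $P$ be the normalizer of $N$, and let $M=K\cap P$. The boundary of $X$ is the sphere $S=G/P=K/M$. The dimension of $\fg_{1}$ is even and positive, and that of $\fg_{2}$ is $1$, $3$ or $7$. Thus
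\begin{equation}
 \dim S=2m-1,\qquad Q:=\dim\fg_{1}+2\dim\fg_{2}=2q,
\end{equation}
with integers $m,q\geq 2$. Every $g\in G$ can be written as $ka_{t}k'$ with $k,k'\in K$ and $t=\ell(g)$, and in these coordinates
\begin{equation}\label{eq:haar}
 dg\lesssim e^{Qt}\,dk\,dt\,dk'.
\end{equation}

The subspace $\fg_{-1}$ defines a bracket generating subbundle $H\subset TS$, which we endow with a $K$-invariant metric. The group $G$ preserves $H$ and acts on it conformally. In the language of~\cite{Po}, it acts on the tangent groups by similarities. We let $J_{g}(x)$ be the factor by which $g^{-1}$ stretches $H_{x}$. The Jacobian of $g^{-1}$ is then $J_{g}^{Q}$.

Let $x_{\pm}=\lim_{t\to\pm\infty}a_{t}o$. Each of the open sets $U_{\pm}=S\setminus\{x_{\mp}\}$ is a copy of $N$ with origin $x_{\pm}$. We write $\lambda.x$ for the dilations of $N$ and $|x|$ for a homogeneous norm. On $U_{\pm}$ the element $a_{t}$ acts by $x\mapsto e^{\mp t}.x$, and lengths in $H$ are $c(x)$ times the left-invariant ones, where $c(x)\asymp(1+|x|)^{-2}$. In particular,
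\begin{equation}\label{eq:J}
 J_{a_{t}}(x)=e^{-t}c(e^{-t}.x)\,c(x)^{-1}\qquad\text{on }U_{-}.
\end{equation}
Let $F_{1}$ and $F_{2}$ be disjoint closed subsets of $\oX$. If $g=ka_{t}k'$ with $go\in F_{1}$ and $t$ large, then $k^{-1}(F_{2}\cap S)$ stays in a fixed compact subset of $U_{-}$. Therefore~(\ref{eq:J}) gives
\begin{equation}\label{eq:far}
 J_{g}(x)\lesssim e^{-\ell(g)}\qquad\text{for }go\in F_{1}\text{ and }x\in F_{2}\cap S.
\end{equation}

\subsection{Principal series and Sobolev spaces}
Let $E$ be the Hermitian bundle over $K/M$ associated with a finite-dimensional unitary representation of $M$. Let $\pi_{0}$ be the unitarily induced representation of $G$ on $L^{2}(S,E)$. For $z\in\C$ we define a representation by $\pi_{z}(g)=J_{g}^{-z}\pi_{0}(g)$. It is unitary if $\Re z=0$, and
\begin{equation}\label{eq:pointwise}
 |\pi_{z}(g)u|(x)=J_{g}(x)^{q-\Re z}\,|u(g^{-1}x)|.
\end{equation}
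On $U_{\pm}$ we use the noncompact picture. It represents $u$ by the vector-valued function $\tilde u=c^{q-z}u$, written in a suitable smooth unitary frame, and there
\begin{equation}\label{eq:noncompact}
 \pi_{z}(a_{t})\tilde u(x)=e^{\pm t(q-z)}\,\tilde u(e^{\pm t}.x).
\end{equation}

Let $\nabla_{H}$ be the restriction to $H$ of a $K$-invariant unitary connection on $E$, and set $\Lambda=(1+\nabla_{H}^{*}\nabla_{H})^{1/2}$. For $s\in\R$ let $W^{s}(E)$ be the Hilbert space with norm $\|\Lambda^{s}u\|_{L^{2}}$. The \emph{order} of a differential operator always means its order in the sections of $H$. The following facts are classical (\cite{Fo}, \cite{RS}).\smallskip

(S1) For an integer $s\geq0$, the space $W^{s}$ consists of the sections whose derivatives of order $\leq s$ are in $L^{2}$.\smallskip

(S2) For every real $s$, an operator of order $r$ maps $W^{s+r}$ boundedly to $W^{s}$, and the inclusion $W^{s+1}\subset W^{s}$ is compact.\smallskip

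(S3) If $0\leq s\leq q$ and $Q/p>q-s$, then $W^{s}\subset L^{p}$.\smallskip

We move $\pi_{z}$ from $W^{\Re z}$ to $L^{2}$ by setting
\begin{equation}
 \tpi_{z}(g)=\Lambda^{z}\pi_{z}(g)\Lambda^{-z}.
\end{equation}

\begin{proposition}\label{prop:compact}
1) For each $g\in G$ the map $z\mapsto\tpi_{z}(g)$ is entire for the operator norm, and $\tpi_{z}(g)-\pi_{0}(g)$ is compact.\smallskip

2) For $f\in C^{\infty}(S)$ the operator $\Lambda^{z}f\Lambda^{-z}-f$ is compact.
\end{proposition}
\begin{proof}
By (S1), $\pi_{z}(g)$ is bounded on $W^{s}$ for integers $s\geq 0$. Its norm grows polynomially in $z$ on vertical strips, locally uniformly in $g$. As $\pi_{z}(g)^{*}=\pi_{-\bar z}(g^{-1})$, duality and interpolation extend this to all real $s$. Hence $\tpi_{z}(g)$ is bounded on $L^{2}$, with polynomial growth on vertical strips. Its matrix coefficients between eigenvectors of $\Lambda$ are entire, so it is entire in norm.

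Since $g$ is conformal, we have $\Lambda^{2}\pi_{z+2}(g)-\pi_{z}(g)\Lambda^{2}=\pi_{0}(g)R_{z}$, where $R_{z}$ is a differential operator of order $\leq 1$. By (S2) the operator
\begin{equation}
 \tpi_{z+2}(g)-\tpi_{z}(g)=\Lambda^{z}\pi_{0}(g)R_{z}\Lambda^{-z-2}
\end{equation}
is compact. Thus the image of $\tpi_{z}(g)$ in the Calkin algebra is an entire function of period $2$ with polynomial growth in $\Im z$. Such a function is constant, as its Fourier expansion shows. This proves 1). The proof of 2) is the same, because $[\Lambda^{2},f]$ has order $\leq 1$.
\end{proof}

\begin{proposition}\label{prop:growth}
For every $\varepsilon>0$ there is a constant $C_{\varepsilon}$ such that
\begin{equation}
 \|\tpi_{s}(g)\|\leq C_{\varepsilon}e^{\varepsilon\ell(g)}\qquad\text{for all }g\in G\text{ and }0\leq s\leq q.
\end{equation}
\end{proposition}
\begin{proof}
As $K$ acts unitarily and commutes with $\Lambda$, we may assume that $g=a_{L}$ with $L$ a positive integer. We apply the three lines theorem to $e^{z^{2}}\tpi_{z}(g)$. Since $\tpi_{z}(g)$ is unitary for $\Re z=0$, it suffices to show that $\|\pi_{z}(a_{L})u\|_{W^{q}}\lesssim e^{\varepsilon L}\|u\|_{W^{q}}$ for $\Re z=q$. Here and in the rest of the proof the constants may grow polynomially in $z$. On this line the scalar factor in~(\ref{eq:noncompact}) has modulus $1$.

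Let $X_{I}$ denote a product of $|I|$ left-invariant horizontal vector fields on $N$. For $\lambda>0$ and $\Omega\subset N$ we have
\begin{equation}\label{eq:scaling}
 \|X_{I}(\tilde u(\lambda.\,\cdot))\|_{L^{2}(\Omega)}=\lambda^{|I|-q}\|X_{I}\tilde u\|_{L^{2}(\lambda.\Omega)}.
\end{equation}
If $u$ is supported in a fixed compact subset of $U_{+}$, then so is $\pi_{z}(a_{t})u$ for $t\geq0$, after enlarging this subset to a ball. Taking $\lambda=e^{t}$ in~(\ref{eq:scaling}) we get, for such $u$,
\begin{equation}\label{eq:contract}
 \|\pi_{z}(a_{t})u\|_{W^{q}}\lesssim\|u\|_{W^{q}},\qquad t\geq 0.
\end{equation}

Next, let $u$ be arbitrary and let $\Omega$ be a fixed ball about the origin of $U_{-}$. For $|I|<q$ choose $p$ with $Q/p=|I|+\varepsilon$, where $\varepsilon<1$. By (S3) and H\"older's inequality,
\begin{equation}
 \|X_{I}\tilde u\|_{L^{2}(e^{-j}.\Omega)}\lesssim e^{-j(q-|I|-\varepsilon)}\|u\|_{W^{q}},\qquad j\geq 0.
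\end{equation}
This bound is obvious for $|I|=q$. Combining it with~(\ref{eq:scaling}) for $\lambda=e^{-j}$ we obtain, for each fixed $\chi\in C_{c}^{\infty}(U_{-})$,
\begin{equation}\label{eq:expand}
 \|\chi\,\pi_{z}(a_{j})u\|_{W^{q}}\lesssim e^{\varepsilon j}\|u\|_{W^{q}}.
\end{equation}

Finally, let $\chi_{0}\in C_{c}^{\infty}(U_{-})$ be equal to $1$ near $x_{-}$, and set $\chi_{j}(x)=\chi_{0}(e^{j}.x)$. Writing $1=(1-\chi_{0})+\sum_{j<L}(\chi_{j}-\chi_{j+1})+\chi_{L}$ gives
\begin{multline}
 \pi_{z}(a_{L})u=\pi_{z}(a_{L})(1-\chi_{0})u\\
 +\sum_{j=0}^{L-1}\pi_{z}(a_{L-j})(\chi_{0}-\chi_{1})\pi_{z}(a_{j})u+\chi_{0}\pi_{z}(a_{L})u.
\end{multline}
The functions $1-\chi_{0}$ and $\chi_{0}-\chi_{1}$ have compact support in $U_{+}$. By~(\ref{eq:contract}) and~(\ref{eq:expand}), each of the $L+2$ terms has norm $\lesssim e^{\varepsilon L}\|u\|_{W^{q}}$. As $\varepsilon$ is arbitrary, the result follows.
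\end{proof}

\subsection{The Rumin complex}
For $0\leq k\leq 2m-1$ let $E_{k}$ be the homogeneous bundle on $G/P$ associated with the Lie algebra homology $H_{k}(\fn;\C)$. It is a subquotient of $\Lambda^{k}T^{*}_{\C}S$, and $E_{0}$ is the trivial line bundle. It splits as $E_{k}=\bigoplus_{w}E_{k,w}$ according to the eigenvalues $w\in\{0,\ldots,Q\}$ of $Y$, called \emph{weights}. The natural action of $G$ on the sections of $E_{k,w}$ is $\pi_{q-w}$, and we write it as $u\mapsto gu$.

The Rumin complex of $S$, which is the Bernstein--Gelfand--Gelfand complex of the trivial representation, is a complex of real $G$-equivariant differential operators
\begin{equation}
 0\to C^{\infty}(E_{0})\xrightarrow{D}C^{\infty}(E_{1})\xrightarrow{D}\cdots\xrightarrow{D}C^{\infty}(E_{2m-1})\to 0.
\end{equation}
We shall use the following properties. The first two come from its construction (\cite{Ru}, \cite{CSS}, \cite{CD}). The third is the hypoellipticity theorem of Rumin~\cite{Ru} and Dave--Haller~\cite{DH}.\smallskip

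(R1) The component of $D$ from $E_{k,w}$ to $E_{k+1,w'}$ has order $\leq w'-w$. In the noncompact picture it is left-invariant and homogeneous of degree $w'-w$.\smallskip

(R2) On every open subset of $S$ the complex computes the de Rham cohomology. The wedge product pairs $E_{k,w}$ nondegenerately with $E_{2m-1-k,Q-w}$. Integration gives a $G$-invariant bilinear pairing $\langle\cdot,\cdot\rangle$ of sections, for which $D$ is its own transpose up to sign.\smallskip

(R3) The complex of Hilbert spaces $\bigoplus_{w}W^{q-w}(E_{k,w})$ has closed ranges, and its cohomology is that of $S$.\smallskip

The next lemma shows that cutting the complex in the middle separates the positive Sobolev exponents from the negative ones.

\begin{lemma}\label{lem:weights}
For $k<m$ all the weights of $E_{k}$ are $<q$. The only weight of $E_{m-1}$ is $q-1$, and the only weight of $E_{m}$ is $q+1$.
\end{lemma}
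\begin{proof}
Choose a Cartan subalgebra containing $Y$ and a positive system containing the set $\Delta(\fn)$ of roots of $\fn$. Let $\rho$ be the half-sum of the positive roots. Complex conjugation permutes the roots of $\fg_{2}$, whose number is odd. So $\fg_{2}$ has a real root $\beta$, and $Y$ is the coroot $\beta^{\vee}$.

By Kostant's theorem~\cite{Ko}, each irreducible component of $H_{k}(\fn;\C)$ comes from an element $\sigma$ of the Weyl group such that $\sigma^{-1}\Delta(\fn)$ contains exactly $k$ negative roots, and its weight is $w=(\rho-\sigma\rho)(Y)$. Setting $\beta_{1}=\sigma^{-1}\beta$ we have
\begin{equation}
 q-w=\rho(\beta_{1}^{\vee}),\qquad \sigma^{-1}\Delta(\fn)=\{\alpha:\ \alpha(\beta_{1}^{\vee})>0\}.
\end{equation}
The involution $\alpha\mapsto-s_{\beta_{1}}\alpha$ of the latter set fixes only $\beta_{1}$. It arranges the other elements in $m-1$ pairs, and the sum of each pair is a positive multiple of $\beta_{1}$.

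Suppose that $\beta_{1}>0$. Then $w<q$, and each pair contains at most one negative root, so $k\leq m-1$. If $k=m-1$, then no pair consists of two positive roots. This means that $\beta_{1}$ is the only positive root which $s_{\beta_{1}}$ makes negative. Hence $\beta_{1}$ is simple and $q-w=1$.

If $\beta_{1}<0$, the same argument with the signs reversed gives $k\geq m$, and $q-w=-1$ when $k=m$.
\end{proof}

\section{The resolution of the trivial representation}\label{sec:resolution}

In this section we continue the first half of the Rumin complex into the interior of $X$. By Lemma~\ref{lem:weights} the middle operator is a map
\begin{equation}
 D:W^{1}(E_{m-1})\longrightarrow W^{-1}(E_{m}),
\end{equation}
homogeneous of order two in the noncompact picture. Its range $\cV$ is closed by (R3), and it is invariant under $G$.

\subsection{Square integrability in the middle degree}
For a $K$-finite section $\varphi$ of $E_{m-1}$ and $v\in\cV$ we set
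\begin{equation}
 T_{\varphi}v(g)=\langle v,g\varphi\rangle,\qquad g\in G.
\end{equation}
The map $T_{\varphi}$ intertwines the action of $G$ on $\cV$ with the left translations. By (R2),
\begin{equation}\label{eq:transpose}
 T_{\varphi}D\psi(g)=\langle D\psi,g\varphi\rangle=\pm\langle\psi,gD\varphi\rangle.
\end{equation}

\begin{proposition}\label{prop:square}
The map $T_{\varphi}$ is bounded from $\cV$ to $L^{2}(G)$.
\end{proposition}
\begin{proof}
By the open mapping theorem it is enough to bound $T_{\varphi}D$ on $W^{1}(E_{m-1})$. For $t\geq0$ define a function on $K$ by $\Gamma_{t}\psi(k)=\langle D\psi,ka_{t}\varphi\rangle$. The $K$-translates of $\varphi$ span a finite-dimensional space. In view of~(\ref{eq:haar}) it is therefore enough to prove, for each smooth $\varphi$, that
\begin{equation}\label{eq:square}
 \int_{0}^{\infty}e^{2qt}\|\Gamma_{t}\psi\|^{2}_{L^{2}(K)}\,dt\lesssim\|\psi\|_{W^{1}}^{2}.
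\end{equation}

We first normalize $\varphi$. In the noncompact picture on $U_{-}$, let $p$ be the part of the Taylor expansion of $\varphi$ at $x_{-}$ of homogeneous degree $\leq1$. As $D$ is homogeneous of order two, $Dp=0$. By (R2) we have $p=D\zeta$ on $U_{-}$, because $m-1\geq1$. Cutting off $\zeta$ gives an exact section on $S$ which equals $p$ near $x_{-}$. Subtracting it from $\varphi$ does not change $\Gamma_{t}$, by~(\ref{eq:transpose}). So we may assume that $\varphi$ vanishes to homogeneous order two at $x_{-}$.

We shall use two elementary bounds. First, by Minkowski's inequality,
\begin{equation}\label{eq:young}
 \|k\mapsto\langle u,k\theta\rangle\|_{L^{2}(K)}\lesssim\|u\|_{L^{2}}\|\theta\|_{L^{1}}.
\end{equation}
Second, if $\theta$ is a section of weight $w$, then~(\ref{eq:J}) and~(\ref{eq:pointwise}) give
\begin{equation}\label{eq:L1}
 \|a_{t}\theta\|_{L^{1}}\lesssim e^{-wt}\int_{U_{-}}(1+|x|)^{2w-2Q}(1+e^{-t}|x|)^{-2w}\,|\theta(e^{-t}.x)|\,dx,
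\end{equation}
where $dx$ is the Haar measure of $N$.

Write $\psi=\sum_{j\geq0}\psi_{j}$, where $\psi_{j}$ is the spectral component of $\psi$ for $e^{j}\leq\Lambda<e^{j+1}$. Then $\|\psi_{j}\|_{L^{2}}\lesssim e^{-j}\|\psi_{j}\|_{W^{1}}$ and $\|D\psi_{j}\|_{L^{2}}\lesssim e^{j}\|\psi_{j}\|_{W^{1}}$. We claim that
\begin{equation}\label{eq:offdiag}
 e^{qt}\|\Gamma_{t}\psi_{j}\|_{L^{2}(K)}\lesssim(1+|t-j|)\,e^{-|t-j|}\,\|\psi_{j}\|_{W^{1}}.
\end{equation}

Suppose first that $t\leq j$. The section $D\varphi$ is bounded and has weight $q+1$. For it the integral in~(\ref{eq:L1}) is $\lesssim e^{2t}$, so $\|a_{t}D\varphi\|_{L^{1}}\lesssim e^{(1-q)t}$. Now~(\ref{eq:offdiag}) follows from~(\ref{eq:transpose}) and~(\ref{eq:young}).

Suppose next that $t>j$. Fix $\chi\in C_{c}^{\infty}(U_{-})$ equal to $1$ for $|y|\leq1$ and to $0$ for $|y|\geq2$. Set $\theta_{1}(y)=\chi(e^{t-j}.y)\varphi(y)$ and $\theta_{2}=\varphi-\theta_{1}$. Since $\varphi$ vanishes to order two, $D\theta_{1}$ is bounded uniformly in $t$ and $j$. It is supported in $|y|\leq2e^{j-t}$, so~(\ref{eq:L1}) with $w=q+1$ gives
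\begin{equation}
 \|a_{t}D\theta_{1}\|_{L^{1}}\lesssim e^{-(q+1)t}\int_{|x|\leq2e^{j}}(1+|x|)^{2-Q}dx\lesssim e^{-(q+1)t+2j}.
\end{equation}
The section $\theta_{2}$ is supported in $|y|\geq e^{j-t}$ and satisfies $|\theta_{2}(y)|\lesssim|y|^{2}(1+|y|)^{-2}$. So~(\ref{eq:L1}) with $w=q-1$ gives
\begin{equation}
 \|a_{t}\theta_{2}\|_{L^{1}}\lesssim e^{-(q+1)t}\int_{|x|\geq e^{j}}\frac{dx}{|x|^{Q}(1+e^{-t}|x|)^{Q}}\lesssim(1+t-j)e^{-(q+1)t}.
\end{equation}
We have $\Gamma_{t}\psi_{j}(k)=\pm\langle\psi_{j},ka_{t}D\theta_{1}\rangle+\langle D\psi_{j},ka_{t}\theta_{2}\rangle$. Applying~(\ref{eq:young}) to both terms proves~(\ref{eq:offdiag}) in this case too.

By Schur's test the kernel $(1+|t-j|)e^{-|t-j|}$ is bounded from $\ell^{2}$ to $L^{2}(0,\infty)$. As $\sum\|\psi_{j}\|^{2}_{W^{1}}=\|\psi\|^{2}_{W^{1}}$, this yields~(\ref{eq:square}).
\end{proof}

\begin{proposition}\label{prop:discrete}
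The space $\cV$ has a $G$-invariant inner product whose norm is equivalent to that of $W^{-1}$. With this inner product it is a finite direct sum of discrete series representations.
\end{proposition}
\begin{proof}
The $K$-finite sections of each $E_{k}$ form an admissible $(\fg,K)$-module of finite length. So does the space $\cV_{K}$ of $K$-finite vectors of $\cV$, which is the image under $D$ of the $K$-finite sections of $E_{m-1}$. Let $\varphi_{1},\ldots,\varphi_{r}$ generate the latter module, and set
\begin{equation}
 \|v\|_{0}^{2}=\sum_{i=1}^{r}\|T_{\varphi_{i}}v\|^{2}_{L^{2}(G)}.
\end{equation}
If $\|v\|_{0}=0$, then $v$ annihilates all the translates of the $\varphi_{i}$. It then annihilates all $K$-finite sections, so $v=0$. Thus $\|\cdot\|_{0}$ is an invariant Hilbertian norm, and $\|v\|_{0}\lesssim\|v\|_{W^{-1}}$ by Proposition~\ref{prop:square}. The completion of $\cV$ for this norm is a subrepresentation of $L^{2}(G)^{r}$ with Harish-Chandra module $\cV_{K}$. Hence it is a finite sum of discrete series.

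It remains to prove the opposite inequality. By (R2) the formula $b(v,D\psi)=\langle v,\bar\psi\rangle$ defines an invariant sesquilinear form on $\cV_{K}$. By admissibility $b(v,v')=(Av,v')_{0}$ for an endomorphism $A$ of the $(\fg,K)$-module $\cV_{K}$. This module is a finite sum of irreducible unitary modules, so $A$ is bounded for $\|\cdot\|_{0}$ by Schur's lemma. Therefore, for $K$-finite $v$ and $\psi$,
\begin{equation}
 |\langle v,\bar\psi\rangle|\lesssim\|v\|_{0}\|D\psi\|_{0}\lesssim\|v\|_{0}\|\psi\|_{W^{1}}.
\end{equation}
The pairing identifies $W^{-1}(E_{m})$ with the dual of $W^{1}(E_{m-1})$. Hence $\|v\|_{W^{-1}}\lesssim\|v\|_{0}$ on $\cV_{K}$, and by density on $\cV$.
\end{proof}

We let $f\in C(\oX)$ act on $L^{2}(S,E)$ through its restriction to $S$, and on $L^{2}(G)$ through the function $g\mapsto f(go)$. An operator between two such spaces is called \emph{pseudolocal} if it commutes with $C(\oX)$ modulo compact operators.

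\begin{proposition}\label{prop:pseudolocal}
The operator $T_{\varphi}D\Lambda^{-1}:L^{2}(S,E_{m-1})\to L^{2}(G)$ is pseudolocal.
\end{proposition}
\begin{proof}
By Kasparov's lemma~\cite[Sect.~5.4]{HR}, a bounded operator $T$ is pseudolocal provided that $f_{1}Tf_{2}$ is compact whenever $f_{1},f_{2}\in C(\oX)$ have disjoint supports. By approximation we may take $f_{2}$ smooth on $S$. Then $\Lambda^{-1}f_{2}-f_{2}\Lambda^{-1}$ is compact from $L^{2}$ to $W^{1}$, by Proposition~\ref{prop:compact}. So it suffices to show that $f_{1}T_{\varphi}Df_{2}$ is compact on $W^{1}$. By~(\ref{eq:transpose}) this operator sends $\psi$ to the function
\begin{equation}
 g\longmapsto\pm f_{1}(go)\,\langle\psi,f_{2}\,gD\varphi\rangle.
\end{equation}
As $D\varphi$ has weight $q+1$, it follows from~(\ref{eq:far}) and~(\ref{eq:pointwise}) that $|f_{2}\,gD\varphi|\lesssim e^{-(q+1)\ell(g)}$ on $S$ when $f_{1}(go)\neq0$. By~(\ref{eq:haar}) the square of the Hilbert--Schmidt norm of the operator is $\lesssim\int_{0}^{\infty}e^{-(Q+2)t}e^{Qt}dt<\infty$.
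\end{proof}

\subsection{Dirac operators and the resolution}
We now realize $\cV$ on the symmetric space.

\begin{lemma}\label{lem:dirac}
There are homogeneous Hermitian bundles $\cE^{\pm}$ over $X$ and a bounded, $G$-equivariant, pseudolocal surjection $R:L^{2}(X,\cE^{+})\to L^{2}(X,\cE^{-})$ whose kernel is isomorphic to $\cV$. The composition of this isomorphism with $D\Lambda^{-1}$ is pseudolocal.
\end{lemma}
\begin{proof}
By the theorem of Parthasarathy~\cite{Pa} and Atiyah--Schmid~\cite{AS}, every discrete series representation is the $L^{2}$-kernel of a Dirac operator $\cD$ on $X$ twisted by an irreducible representation of $K$ or of its spin cover. This kernel lies in the even spinors. The twisted spinor bundle is homogeneous under $G$ itself, since the center of a covering group acts on it by the same scalar as on the kernel.

Let us check that $0$ is isolated in the spectrum of $\cD$. By the Plancherel theorem, the space of $L^{2}$-spinors is the sum of finitely many discrete series and of direct integrals of finitely many families of unitary principal series $\pi_{\xi,i\nu}$, where $\xi\in\hat M$ and $\nu\in\R$. By Parthasarathy's formula, $\cD^{2}$ is a Casimir operator plus a constant. So it acts by a scalar on each discrete series, and by $c_{\xi}+\nu^{2}$ on $\pi_{\xi,i\nu}$, for a suitable normalization of $\nu$ and some $c_{\xi}\geq0$.

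By the theorem of Huang and Pand\v{z}i\'c~\cite{HP}, all irreducible unitary representations on which $\cD$ has a nonzero kernel have the same infinitesimal character, determined by the twisting representation. Here this character is regular, being that of a discrete series. The infinitesimal character of $\pi_{\xi,0}$ is orthogonal to the real root, so it is singular. Hence $c_{\xi}>0$ for each $\xi$ which occurs, and $0$ is isolated.

Let $\cD$ now denote the direct sum of the Dirac operators of the summands of $\cV$ given by Proposition~\ref{prop:discrete}. Let $R$ be the part of $\cD(1+\cD^{2})^{-1/2}$ which acts on even spinors. It is equivariant and surjective, and its kernel is isomorphic to $\cV$.

The smooth functions on $X$ which extend continuously to $\oX$ and whose gradient vanishes at infinity are dense in $C(\oX)$, as one sees in polar coordinates. For such a function $f$ the commutator $[\cD,f]$ is a bundle map vanishing at infinity. By Rellich's lemma $[\cD,f](\cD\pm i)^{-1}$ is compact. The usual resolvent integral for $(1+\cD^{2})^{-1/2}$ then shows that $[R,f]$ is compact (see~\cite{BJ}).

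Finally, view $L^{2}(X,\cE^{+})$ as a space of vector-valued functions on $G$, and let $T:\cV\to\ker R$ be an equivariant isomorphism. By elliptic regularity, evaluation at the identity is continuous on $\ker R$. Its components give $K$-finite continuous linear forms on $\cV$. By the Hahn--Banach theorem and averaging over $K$, each of them has the form $\langle\cdot,\varphi\rangle$ with $\varphi$ a $K$-finite section of $E_{m-1}$. By equivariance the components of $T$ are the corresponding maps $T_{\varphi}$, and Proposition~\ref{prop:pseudolocal} applies.
\end{proof}

We can now assemble the complex. Set
\begin{equation}
 \cH_{k}=L^{2}(S,E_{k})\ \ (k<m),\qquad\cH_{m}=L^{2}(X,\cE^{+}),\qquad\cH_{m+1}=L^{2}(X,\cE^{-}).
\end{equation}
For $k<m$ we identify $\cH_{k}$ with $\bigoplus_{w}W^{q-w}(E_{k,w})$ by means of the operators $\Lambda^{q-w}$. We define $d:\cH_{k}\to\cH_{k+1}$ to be $D$ for $k<m-1$, to be $TD$ for $k=m-1$, and to be $R$ for $k=m$. For $0\leq\tau\leq1$ let $\Pi_{\tau}$ be the representation of $G$ on $\cH=\bigoplus\cH_{k}$ which is $\tpi_{\tau(q-w)}$ on $L^{2}(S,E_{k,w})$, and which is the natural unitary representation on $\cH_{m}$ and $\cH_{m+1}$.

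\begin{definition}\label{def:path}
A subexponential path is a family $(\alpha_{t})_{0\leq t\leq1}$ of representations of $G$ on a separable Hilbert space such that:\smallskip

(i) the maps $(t,g)\mapsto\alpha_{t}(g)$ and $(t,g)\mapsto\alpha_{t}(g)^{*}$ are strongly continuous, and $t\mapsto\alpha_{t}(g)$ is norm continuous for each $g$;\smallskip

(ii) for every $\varepsilon>0$ we have $\sup_{t,g}e^{-\varepsilon\ell(g)}\|\alpha_{t}(g)\|<\infty$.
\end{definition}

By Lemma~\ref{lem:weights} all the exponents $\tau(q-w)$ lie in $[0,q]$. So Propositions~\ref{prop:compact} and~\ref{prop:growth} show that $(\Pi_{\tau})$ is a subexponential path, the strong continuity being clear on smooth sections. They also show that $\Pi_{\tau}(g)-\Pi_{0}(g)$ is compact.

The operator $d$ commutes with $\Pi_{1}(G)$ by construction. By (R3) and Lemma~\ref{lem:dirac}, the only cohomology of $(\cH,d)$ is the line of constant functions in degree $0$.

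For $k<m-1$ the components of $d$ are the operators $\Lambda^{q-w'}D\Lambda^{w-q}$. They are pseudolocal by the second part of Proposition~\ref{prop:compact}, because $[D,f]$ has order $\leq w'-w-1$ for smooth $f$. The last two arrows are pseudolocal by Lemma~\ref{lem:dirac}. We have established the following result.

\begin{theorem}\label{thm:resolution}
The complex $(\cH,d)$ and the subexponential path $(\Pi_{\tau})$ have the following properties.\smallskip

1) The operator $d$ commutes with $\Pi_{1}(G)$. The complex is exact except in degree $0$, where its cohomology is a line $L$ on which $\Pi_{1}$ is trivial.\smallskip

2) The representation $\Pi_{0}$ is unitary and covariant for the action of $C(\oX)$, and $d$ is pseudolocal.\smallskip

3) The operator $\Pi_{\tau}(g)-\Pi_{0}(g)$ is compact for all $\tau$ and $g$, and it vanishes for $g\in K$.
\end{theorem}

\section{The assembly map of a rank one group}\label{sec:assembly}

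In this section we turn Theorem~\ref{thm:resolution} into a homotopy from $\gamma$ to $1$, and we show that this homotopy acts on the $K$-theory of reduced crossed products.

\subsection{The element $\gamma$}
The commutative ring $R(G)=KK^{G}(\C,\C)$ acts on all the groups $KK^{G}(A,B)$ and, by descent, on $K_{*}(A\rtimes_{r}G)$. Kasparov~\cite{Ka2} constructed an idempotent $\gamma\in R(G)$ with the following properties (see also~\cite{BCH}, \cite{GJV}).\smallskip

(K1) The map~(\ref{eq:assembly}) is injective, and its range is $\gamma\cdot K_{*}(A\rtimes_{r}G)$.\smallskip

(K2) The restrictions of $\gamma$ to $K$ and to the amenable group $P$ are equal to $1$. The restriction map $\gamma R(G)\to R(K)$ is injective.\smallskip

The next lemma is the argument of~\cite{JK}.

\begin{lemma}\label{lem:JK}
If $\delta\in R(G)$ lies in the image of $KK^{G}(C(\oX),\C)$ and restricts to $1$ in $R(K)$, then $\delta=\gamma$.
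\end{lemma}
\begin{proof}
By (K2) and induction from $K$ and $P$, the idempotent $1-\gamma$ annihilates $KK^{G}_{*}(C_{0}(X),\C)$ and $KK_{*}^{G}(C(S),\C)$. The Poisson integral is an equivariant unital positive section of the extension
\begin{equation}
 0\to C_{0}(X)\to C(\oX)\to C(S)\to0.
\end{equation}
So this extension gives an exact sequence in $KK^{G}$~\cite{BS}, and $(1-\gamma)^{2}=1-\gamma$ annihilates $KK^{G}(C(\oX),\C)$. Thus $\delta\in\gamma R(G)$, and $\delta=\gamma$ by (K2).
\end{proof}

Two unitary representations on the same Hilbert space which differ by compact operators define an element of $R(G)$, namely the class of the identity operator from the first to the second.

\begin{proposition}\label{prop:homotopy}
There are subexponential paths $(\alpha_{t})$ and $(\beta_{t})$ on one Hilbert space such that:\smallskip

(i) $\alpha_{t}(g)-\beta_{t}(g)$ is compact for all $t$ and $g$;\smallskip

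(ii) $\alpha_{0}$ and $\beta_{0}$ are unitary, and the pair $(\alpha_{0},\beta_{0})$ represents $\gamma-1$;\smallskip

(iii) $\alpha_{1}=\beta_{1}$.
\end{proposition}
\begin{proof}
Let $Z_{k}=\ker d\cap\cH_{k}$, so that $Z_{0}=L$. The operator $d$ maps $Z_{k}^{\perp}$ isomorphically onto $Z_{k+1}$. Let $h$ be the inverse of this map on $Z_{k+1}$, extended by zero on $L$ and on each $Z_{k}^{\perp}$. Let $\cH^{\pm}$ be the even and odd parts of $\cH$. Then
\begin{equation}
 F=d+h:\cH^{+}\longrightarrow\cH^{-}
\end{equation}
is surjective, and its kernel is $L$. We denote by $F_{1}$ the partial isometry in its polar decomposition.

By Theorem~\ref{thm:resolution}, $d$ commutes modulo compact operators with $C(\oX)$ and $\Pi_{0}(G)$. Both sets are stable under adjoints, so the same is true of every element of the unital $C^{*}$-algebra generated by $d$. As $d$ has closed range, this applies to $h$ and to the orthogonal projection onto $\ker d$. It therefore applies to $F$, $|F|$ and $F_{1}$.

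The cocycle $g\mapsto\Pi_{0}(g)F_{1}\Pi_{0}(g)^{-1}-F_{1}$ takes values in the separable space of compact operators. It is weakly continuous and bounded, hence measurable. It is then norm continuous, as one sees by averaging the cocycle identity against a function in $C_{c}(G)$. Thus $(\cH,\Pi_{0},F_{1})$ is a cycle for $KK^{G}(C(\oX),\C)$. The operator $F_{1}$ is $K$-equivariant with index $L$. By Lemma~\ref{lem:JK} the image of this cycle in $R(G)$ is $\gamma$.

Define an invertible operator $U:\cH^{+}\to\cH^{-}\oplus L$ as the sum of $F$ and the orthogonal projection onto $L$. To a graded representation $\Pi=\Pi^{+}\oplus\Pi^{-}$ on $\cH$ and an invertible operator $V:\cH^{+}\to\cH^{-}\oplus L$ we associate the pair
\begin{equation}
 \alpha=\Pi^{+},\qquad\beta=V^{-1}(\Pi^{-}\oplus1)V,
\end{equation}
where $1$ is the trivial representation on $L$. We deform $(\Pi,V)$ in three stages.

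First, take $\Pi=\Pi_{0}$ and $V=U|U|^{-r}$, with $r$ going from $1$ to $0$. For $r=1$ the operator $V$ is unitary and the pair represents $\gamma-1$.

Second, take $V=U$ and $\Pi=\Pi_{\tau}$, with $\tau$ going from $0$ to $1$.

Third, keep $V=U$. As $\Pi_{1}$ preserves $Z_{k}$, it is triangular in the decomposition $\cH_{k}=Z_{k}\oplus Z_{k}^{\perp}$. Its off-diagonal entry is compact, because that of $\Pi_{0}$ is. We multiply this entry by a parameter going from $1$ to $0$, which gives a subexponential path of representations. At the end we have the direct sum of the representations induced by $\Pi_{1}$ on the spaces $Z_{k}$ and $\cH_{k}/Z_{k}$. This representation commutes exactly with $d$ and $h$ and is trivial on $L$. Hence $\alpha=\beta$ at the end.

Throughout the deformation $\Pi(g)-\Pi_{0}(g)$ is compact, and $V$ intertwines $\Pi_{0}^{+}$ with $\Pi_{0}^{-}\oplus1$ modulo compact operators. This gives (i).
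\end{proof}

\subsection{Descent of subexponential paths}
The argument of this subsection is due to Higson and Lafforgue (\cite{La2}, see also~\cite{GJV}). It rests on the following property of $X$.

\begin{lemma}\label{lem:cover}
There is an integer $N_{0}$ such that, for every $r\geq1$, the space $X$ has a countable Borel partition into sets of diameter $\leq8r$ of which each ball of radius $r$ meets at most $N_{0}$.
\end{lemma}
\begin{proof}
One set is the ball of radius $3r$ about $o$. For $k\geq3$ project the shell $kr\leq\op{dist}(o,\cdot)<(k+1)r$ radially onto the sphere of radius $(k-2)r$. Choose a maximal $1$-separated subset of this sphere, and divide the sphere into Borel cells, each within distance $1$ of its own point of this subset. The preimages of the cells in the shell have diameter $\leq6r+2$.

A ball of radius $r$ meets at most three shells. If two of its points lie in the $k$-th shell, the geodesic between them stays at distance $\geq(k-1)r$ from $o$. As the curvature is $\leq-1$, their projections are at distance $\leq2re^{-r}\leq1$. So the chosen points of all the cells involved lie in a ball of radius $3$. Their number is bounded because $X$ is homogeneous.
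\end{proof}

Let $A$ be a separable $G$-$C^{*}$-algebra and set $\cA=A\rtimes_{r}G$. We write $u_{g}$ for the canonical unitary multipliers of $\cA$, and $\cK$ for the algebra of compact operators. A subexponential path $(\alpha_{t})$ defines an algebra homomorphism from $C_{c}(G,A)$ to the multipliers of $C([0,1],\cK)\otimes\cA$ by
\begin{equation}
 \alpha(f)=\int_{G}\alpha_{\bullet}(g)\otimes f(g)u_{g}\,dg.
\end{equation}

\begin{lemma}\label{lem:estimate}
For every $\varepsilon>0$ there is a constant $C_{\varepsilon}$ such that $\|\alpha(f)\|\leq C_{\varepsilon}e^{\varepsilon r}\|f\|_{\cA}$ whenever $r\geq1$ and $f$ is supported in $\{\ell\leq r\}$.
\end{lemma}
\begin{proof}
Fix $t$ and a faithful representation of $A$. In the corresponding regular representation of $\cA$, the value of $\alpha(f)$ at $t$ acts on vector-valued $L^{2}$-functions on $G$, with kernel
\begin{equation}
 \alpha_{t}(xy^{-1})\otimes x^{-1}\!\cdot f(xy^{-1}),\qquad x,y\in G.
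\end{equation}
This kernel vanishes unless $\op{dist}(x^{-1}o,y^{-1}o)=\ell(xy^{-1})\leq r$.

Pull back the sets of Lemma~\ref{lem:cover} and their $r$-neighborhoods by the map $x\mapsto x^{-1}o$. We get a partition $(\Omega_{i})$ of $G$, and sets $\Omega_{i}^{+}\supset\Omega_{i}$ which cover each point at most $N_{0}$ times. Choose $x_{i}\in\Omega_{i}$. The identity $\alpha_{t}(xy^{-1})=\alpha_{t}(xx_{i}^{-1})\alpha_{t}(x_{i}y^{-1})$ writes $1_{\Omega_{i}}\alpha_{t}(f)1_{\Omega_{i}^{+}}$ as the product of $1\otimes f$ with two multiplication operators. Each of these has norm at most $b=\sup\{\|\alpha_{t}(g)\|:\ell(g)\leq9r\}$. Hence
\begin{equation}
 \|\alpha_{t}(f)\xi\|^{2}=\sum_{i}\|1_{\Omega_{i}}\alpha_{t}(f)1_{\Omega_{i}^{+}}\xi\|^{2}\leq N_{0}\,b^{4}\|f\|_{\cA}^{2}\|\xi\|^{2},
\end{equation}
and the lemma follows from Definition~\ref{def:path}.
\end{proof}

\begin{proposition}\label{prop:descent}
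The element $\gamma$ acts as the identity on $K_{*}(A\rtimes_{r}G)$.
\end{proposition}
\begin{proof}
Replacing $A$ by its suspension if necessary, we need only treat $K_{0}$. Let $(\alpha_{t})$ and $(\beta_{t})$ be as in Proposition~\ref{prop:homotopy}. Let $\cB$ be the Banach algebra obtained by completing $C_{c}(G,A)$ for the norm $\max(\|f\|_{\cA},\|\alpha(f)\|,\|\beta(f)\|)$, and let $\iota:\cB\to\cA$ be the natural homomorphism.

We first show that $\iota_{*}:K_{0}(\cB)\to K_{0}(\cA)$ is surjective. Let $f$ be a matrix over $C_{c}(G,A)$ supported in $\{\ell\leq r\}$. Its $j$-th power is supported in $\{\ell\leq jr\}$, so Lemma~\ref{lem:estimate} gives $\|f^{j}\|_{\cB}\lesssim e^{\varepsilon jr}\|f\|_{\cA}^{j}$ for every $\varepsilon>0$. Thus the spectral radius of $f$ over $\cB$ is at most $\|f\|_{\cA}$.

Now let $p$ be a projection in a matrix algebra over the unitization of $\cA$. Approximate it by $x=p_{0}+f$, where $p_{0}$ is the scalar part of $p$ and $f$ is a matrix over $C_{c}(G,A)$. Then $x^{2}-x$ is a matrix over $C_{c}(G,A)$, and we may assume that $\|x^{2}-x\|_{\cA}<1/4$. It follows that the spectrum of $x$ over the unitization of $\cB$ does not meet the line $\Re z=1/2$. The holomorphic functional calculus gives an idempotent over the unitization of $\cB$. If $x$ is close enough to $p$, the image of this idempotent is close to $p$ and so is equivalent to it. This proves the surjectivity.

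Next, the function $g\mapsto\alpha_{\bullet}(g)-\beta_{\bullet}(g)$ takes values in the separable space $C([0,1],\cK)$. It is weakly continuous and locally bounded, hence locally Bochner integrable. So for $f\in C_{c}(G,A)$ the difference $\alpha(f)-\beta(f)$ is the image of an element of $L^{1}(G,C([0,1],\cK)\otimes A)$, and it lies in
\begin{equation}
 \mathcal{I}=C([0,1],\cK)\otimes\cA.
\end{equation}
Therefore $(\alpha,\beta)$ is a continuous homomorphism from $\cB$ to the algebra of pairs of multipliers of $\mathcal{I}$ which agree modulo $\mathcal{I}$. This algebra is a split extension of $M(\mathcal{I})$ by $\mathcal{I}$, so we obtain a map
\begin{equation}
 K_{0}(\cB)\longrightarrow K_{0}(\mathcal{I})=K_{0}(C([0,1])\otimes\cA).
\end{equation}
Its compositions with the evaluations at $t=0$ and $t=1$ are equal. At $t=1$ we get zero, since $\alpha_{1}=\beta_{1}$. At $t=0$ the pair factors through $\iota$, and it is the quasihomomorphism which defines the descent of $\gamma-1$. Hence $(\gamma-1)\iota_{*}=0$. As $\iota_{*}$ is surjective, the proof is complete.
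\end{proof}

\subsection{The conjecture with coefficients}\label{sub:main}
Proposition~\ref{prop:descent} and (K1) show that $\mu_{A}$ is bijective for $PU(n,1)$, $PSp(n,1)$ and $F_{4(-20)}$. To reach other groups we use the following known results, in which all groups are second countable.\smallskip

(P1) The conjecture with coefficients holds for groups with the Haagerup property, and in particular for amenable groups~\cite{HK}.\smallskip

(P2) It passes to closed subgroups~\cite{CE}.\smallskip

(P3) Let $G_{0}$ be a closed normal subgroup of $G$. If the conjecture with coefficients holds for $G/G_{0}$ and for the preimage in $G$ of every compact subgroup of $G/G_{0}$, then it holds for $G$ (\cite{CE}, \cite{CEO}).\smallskip

By (P1) and (P3) the conjecture passes from $G/G_{0}$ to $G$ when $G_{0}$ is amenable. This applies to the center of $Sp(n,1)$. The isometry groups of real and complex hyperbolic spaces have the Haagerup property, so they are covered by (P1). We arrive at the main result of the paper.

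\begin{theorem}\label{thm:main}
Every connected simple Lie group $G$ of real rank one satisfies the Baum--Connes conjecture with coefficients. In particular, for $G=Sp(n,1)$ and $G=F_{4(-20)}$ the assembly map
\[
 \mu_{A}:K_{*}^{\op{top}}(G;A)\longrightarrow K_{*}(A\rtimes_{r}G)
\]
is an isomorphism for every separable $G$-$C^{*}$-algebra $A$.
\end{theorem}

Recall that the quotient of a connected locally compact group by its amenable radical is a finite product of noncompact adjoint simple Lie groups.

\begin{corollary}\label{cor:connected}
Let $G$ be a second countable connected locally compact group for which all these simple factors have real rank one. Then every closed subgroup of $G$ satisfies the Baum--Connes conjecture with coefficients.
\end{corollary}
\begin{proof}
Suppose that $G_{1}$ and $G_{2}$ satisfy the conjecture. For a compact subgroup $C\subset G_{2}$, the group $G_{1}\times C$ is an extension of $G_{1}$ by an amenable group, so it satisfies the conjecture. By (P3) so does $G_{1}\times G_{2}$. Hence Theorem~\ref{thm:main} gives the conjecture for the quotient of $G$ by its amenable radical, and therefore for $G$. It remains to apply (P2).
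\end{proof}

This covers all discrete subgroups of products of rank one groups, with no assumption of finite generation or geometric finiteness. In particular, when such a subgroup is torsion-free its reduced $C^{*}$-algebra has no nontrivial idempotent (see~\cite{BCH}).

\begin{corollary}\label{cor:hyperbolic}
Let $G$ be a second countable, compactly generated locally compact group whose word metric is Gromov hyperbolic. Then $G$ satisfies the Baum--Connes conjecture with coefficients.
\end{corollary}
\begin{proof}
By (P1) we may assume that $G$ is not amenable. By~\cite[Sect.~5]{CCMT} it then has a compact normal subgroup $G_{0}$ such that $G/G_{0}$ is either totally disconnected or an open subgroup of the isometry group of a rank one symmetric space of noncompact type. It suffices to treat $G/G_{0}$.

In the first case $G/G_{0}$ acts continuously, properly and cocompactly on a connected locally finite graph, which is hyperbolic. Lafforgue~\cite{La3} proved the conjecture with coefficients for every locally compact group acting continuously, properly and isometrically on a hyperbolic, weakly geodesic, uniformly locally finite metric space. This applies to the vertex set of the graph.

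In the second case the group has the Haagerup property if the symmetric space is real or complex hyperbolic. Otherwise the isometry group is $PSp(n,1)$ or $F_{4(-20)}$, which is connected, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}
For $Sp(n,1)$, $n\geq 2$, and $F_{4(-20)}$, property~(T) prevents the paths of Proposition~\ref{prop:homotopy} from being unitary. For simple groups of higher rank, Lafforgue's strong property~(T) rules out subexponential paths as well (see~\cite{La2}). So among simple Lie groups Theorem~\ref{thm:main} covers all the cases which a homotopy of this kind can reach.
\end{remark}

\end{document}
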